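# Learning monotone decision trees to inverse-polynomial error in almost polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that polynomial-size monotone decision trees can be learned to error $1/\mathrm{poly}(n)$ in time $n^{O(\log\log n)}$, from polynomially many uniform random examples and no queries. The algorithm of O'Donnell and Servedio runs in polynomial time only for constant error, and at inverse-polynomial error the best known runtime was $n^{O(\log n)}$. The same guarantee holds for *all* polynomial-size decision trees if the learner also sees the labels of the neighbors of its examples.

Our main tool is a way of following the greedy, most-influential-variable tree to depths that no training example reaches. It also gives an exact learner for monotone functions of logarithmic degree, and an $n^{O((\log\log n)^2)}$-time learner for monotone functions that have both a polynomial-size DNF and a polynomial-size CNF.

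## 1 Introduction

With membership queries, decision trees can be learned under the uniform distribution in time $\mathrm{poly}(n,s,1/\varepsilon)$, where $s$ is the size of the tree and $\varepsilon$ is the error [KM93]. With random examples alone, the problem includes learning juntas, and statistical query algorithms need time $n^{\Omega(\log s)}$ [BFJ+94].

Monotone trees avoid this barrier, since their relevant variables are correlated with the label. O'Donnell and Servedio [OS07] learn them from random examples in time $\mathrm{poly}(n,s^{1/\varepsilon^2})$. Blanc, Lange, Qiao, and Tan [BLQT21] achieve time $n^{O(\log\log n)}$ for $s=\mathrm{poly}(n)$ and $\varepsilon\ge 1/\mathrm{polylog}(n)$. At $\varepsilon=1/n$, however, neither algorithm improves on the $n^{O(\log n)}$ bound that Ehrenfeucht and Haussler [EH89] obtained for arbitrary trees.

Our main result improves on that bound for every inverse-polynomial $\varepsilon$.

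**Theorem 1.** *There is an algorithm that takes $s\ge2$, $\varepsilon\in(0,\frac12]$, and $\mathrm{poly}(s/\varepsilon)\cdot\log n$ uniform random examples labeled by a monotone function $f:\{\pm1\}^n\to\{0,1\}$ computed by a size-$s$ decision tree. It runs in time*
$$\mathrm{poly}(n)\cdot(s/\varepsilon)^{O(\log\log(s/\varepsilon))}$$
*and w.h.p. outputs a hypothesis of error at most $\varepsilon$. The hypothesis is a threshold of a polynomial with $\mathrm{poly}(s/\varepsilon)$ monomials.*

The runtime is polynomial whenever $s/\varepsilon\le n^{O(1/\log\log n)}$. At error $1/s$, the earlier bounds were polynomial only for $s\le 2^{O(\sqrt{\log n})}$.

Monotonicity can be replaced by the weakest queries in the model of Awasthi, Feldman, and Kanade [AFK13]. A *1-local query* asks for the label of a point that differs from one of the random examples in a single coordinate.

**Theorem 2.** *With 1-local queries, Theorem 1 holds for all size-$s$ decision trees, monotone or not.*

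Our method also applies to functions that need not have polynomial-size trees.

**Theorem 3.** *A monotone function $f:\{\pm1\}^n\to\{0,1\}$ of real degree at most $d$, where $d\ge2$, can w.h.p. be recovered exactly from $2^{O(d)}\log n$ uniform random examples in time $\mathrm{poly}(n)\cdot d^{O(d)}$. With 1-local queries, monotonicity is not needed.*

**Theorem 4.** *Let $\lambda=\log(ns/\varepsilon)$. A monotone function that has both an $s$-term DNF and an $s$-clause CNF can w.h.p. be learned to error $\varepsilon$ from uniform random examples in time*
$$\mathrm{poly}(n)\cdot\lambda^{O(\log s\,\cdot\,\log(\lambda/\varepsilon))}.$$
*For $s=\mathrm{poly}(n)$ and $\varepsilon\ge1/\mathrm{polylog}(n)$, this is $n^{O((\log\log n)^2)}$.*

### 1.1 Background and context

Table 1 compares Theorem 1 with earlier algorithms that use only random examples.

| Reference | Targets | Running time | At $s=1/\varepsilon=n$ |
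|---|---|---|---|
| [EH89] | All trees | $n^{O(\log s)}\cdot\mathrm{poly}(1/\varepsilon)$ | $n^{O(\log n)}$ |
| [OS07] | Monotone trees | $\mathrm{poly}(n,s^{1/\varepsilon^2})$ | Exponential |
| [Fel12] | Monotone DNFs | $\mathrm{poly}(n)\cdot(s\log(s/\varepsilon))^{O(\log(s/\varepsilon))}$ | $n^{O(\log n)}$ |
| [BLQT21] | Monotone trees | $\mathrm{poly}(n)\cdot(s/\varepsilon)^{O(\log((\log s)/\varepsilon))}$ | $n^{O(\log n)}$ |
| **This work** | Monotone trees | $\mathrm{poly}(n)\cdot(s/\varepsilon)^{O(\log\log(s/\varepsilon))}$ | $n^{O(\log\log n)}$ |

*Table 1: Learning from uniform random examples.*

The baseline for Theorem 3 is to find the at most $d2^{d-1}$ relevant variables [NS94] and estimate every low-degree coefficient on them. This takes time $\mathrm{poly}(n)\cdot2^{O(d^2)}$. The baseline for Theorem 4 is Feldman's algorithm [Fel12], which takes time $n^{O(\log n)}$ even for constant $\varepsilon$. For monotone DNFs with no bound on CNF size, superpolynomial statistical query lower bounds are known [FG26].

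**Algorithms with limited queries.** Decision trees can be learned in polynomial time with $O(\log n)$-local queries [AFK13], or from a random walk on the cube [BMOS05]. Both algorithms compare labels at points that differ in many coordinates. Theorem 2 uses only edges of the cube. It is specific to the uniform distribution: in the distribution-free setting, queries of constant locality do not help to learn decision trees [BDS20].

**What we do not prove.** Our runtime is not polynomial. Our algorithms are also improper and assume the realizable setting, whereas that of [BLQT21] is proper and agnostic. In particular, we do not settle the question of [BLQT21, BLQT22] of whether decision trees can be properly learned in polynomial time. For monotone trees, our improvement over that work is in the dependence on the error.

## 2 Overview of our approach

**The greedy tree.** Consider the tree that queries the most influential variable of $f$ and recurses on both restrictions. The analysis of Blanc, Lange, and Tan [BLT20] shows that it reaches error $\varepsilon$ at depth $t=\mathrm{polylog}(s/\varepsilon)$. For monotone $f$, influences are correlations, so the top of this tree can be built from random examples.

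Two obstacles arise further down. The tree has $2^t$ leaves, too many to write. More seriously, a node at depth $t$ is reached by a $2^{-t}$ fraction of the examples, so almost all such nodes receive none. The first obstacle can be avoided by computing only the path of a given input, as in [BGLT20, BLT22]. The second remains even for one path.

### 2.1 Our algorithm and its analysis

The influence of $x_i$ at a node is the mean, over a subcube, of the function that indicates whether flipping $x_i$ changes $f$. This indicator is itself a small decision tree, so it is close to a polynomial $g_i$ of degree $k=O(\log(s/\varepsilon))$.

A polynomial-size sample lets us estimate any one coefficient of $g_i$. Finding the large coefficients appears to require a search through $n^k$ candidates. But the mean of $g_i$ over a subcube involves only monomials in the variables that the subcube fixes. At depth $t$ there are at most
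$$(t+1)^k=(s/\varepsilon)^{O(\log\log(s/\varepsilon))}$$
of these, and we can estimate all of them.

Adding so many noisy estimates could amplify their errors, especially since the estimates also choose the subcube. We avoid this by using one sample throughout and rounding small estimates to zero. The sample then defines a single polynomial $g_i$, which we never write down and which is accurate in $L_2$. Averaging over the leaves of any decision tree contracts $L_2$, so the estimated influences are accurate on average at every depth.

This gives a procedure that evaluates a good approximation to $f$ at any point we choose. It can therefore answer the membership queries of the Kushilevitz–Mansour algorithm, which produces a polynomial-size hypothesis.

The potential argument below is that of [BLT20], adapted to influences that are correct only on average. Rounding small Fourier estimates to zero to save samples also appears in [EI22]. Our contribution is the use of one implicit polynomial per variable to compute influences at nodes that the sample does not reach.

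## 3 Preliminaries

Expectations are over uniform $\boldsymbol x\sim\{\pm1\}^n$, and $\log$ is base 2. "With high probability" means with probability at least $0.99$. We write $\chi_S(x)=\prod_{i\in S}x_i$ and $\hat g(S)=\mathbb E[g\chi_S]$. The size of a tree is its number of leaves, and no path queries a variable twice.

A restriction $\pi$ fixes the variables in a set $\mathrm{dom}(\pi)$, and $g_\pi$ is the resulting subfunction of $g$. A monomial containing a free variable has mean zero, so
$$\mathbb E[g_\pi]=\sum_{S\subseteq\mathrm{dom}(\pi)}\hat g(S)\chi_S(\pi).\tag{1}$$

**Definition 5** (Influence). For $f:\{\pm1\}^n\to\{0,1\}$ and $i\in[n]$, let
$$f^{(i)}(x)=\mathbb 1[f(x)\ne f(x^{\oplus i})],$$
where $x^{\oplus i}$ is $x$ with coordinate $i$ flipped. We also set $f^{(0)}=f$. Define
$$\mathrm{Inf}_i(f)=\mathbb E[f^{(i)}],\qquad \mathrm{Inf}(f)=\sum_{i=1}^n\mathrm{Inf}_i(f),\qquad \mathrm{bias}(f)=\min\{\mathbb E f,\,1-\mathbb E f\}.$$

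For every variable $i\notin\mathrm{dom}(\pi)$,
$$\mathrm{Inf}_i(f_\pi)=\mathbb E\big[(f^{(i)})_\pi\big].\tag{2}$$
If $f$ is monotone and $i\ge1$, then $f^{(i)}=f_{x_i=1}-f_{x_i=-1}$. In that case
$$\widehat{f^{(i)}}(S)=\begin{cases}2\hat f(S\cup\{i\})&\text{if } i\notin S,\\ 0&\text{if } i\in S.\end{cases}\tag{3}$$

**Fact 6** (Properties of decision trees). *Let $f:\{\pm1\}^n\to\{0,1\}$ have a decision tree of size at most $s$, where $s\ge2$, and let $\beta=\mathrm{bias}(f)$. Then:*

1. $\sum_S|\hat f(S)|\le s$, *and* $\sum_{|S|>k}\hat f(S)^2\le s2^{-k}$ *for every* $k$.
2. $\max_i\mathrm{Inf}_i(f)\ge 2\beta/\log s$.
3. $2\beta\le\mathrm{Inf}(f)\le\log s$.
4. $\mathrm{Inf}(f)\le2\beta\log(s/\beta)$, *where the right side is $0$ if $\beta=0$.*

*Proof.* The function $f$ is the sum of the indicators of its 1-leaves. The absolute values of the coefficients of each indicator sum to 1. Keeping only leaves of depth at most $k$ gives a degree-$k$ Boolean function that differs from $f$ with probability at most $s2^{-k}$. This proves item 1.

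The average depth of the tree is the entropy of a random leaf, so it is at most $\log s$. The OSSS inequality [OSSS05] states that $4\beta(1-\beta)$ is at most the average depth times the largest influence. Since $4\beta(1-\beta)\ge2\beta$, item 2 follows.

The lower bound in item 3 follows from the Poincaré inequality $4\beta(1-\beta)\le\mathrm{Inf}(f)$. The upper bound holds because an input can be sensitive only to variables on its own path.

For item 4, let $p_1,\dots,p_r$ be the probabilities of the leaves carrying the less likely value, so that $r\le s$ and $\sum_jp_j=\beta$. Every edge on which $f$ changes has exactly one endpoint in these leaves, and leaf $j$ has depth $\log(1/p_j)$. By concavity of the logarithm,
$$\mathrm{Inf}(f)\le2\sum_jp_j\log(1/p_j)\le2\beta\log(s/\beta).\qquad\blacksquare$$

**Fact 7** ([GL89, KM93]). *Given query access to $h:\{\pm1\}^n\to\{0,1\}$ and $\tau,\delta\in(0,1)$, one can compute in time $\mathrm{poly}(n,1/\tau,\log(1/\delta))$ a list of $O(1/\tau^2)$ sets. With probability at least $1-\delta$, the list contains every $S$ with $|\hat h(S)|\ge\tau$.*

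## 4 Our evaluation lemma

We first show how to evaluate $f$ approximately, given individual coefficients of polynomials that approximate the functions $f^{(i)}$.

**Definition 8** (Sketch). A *$(k,\eta)$-sketch* of $f$ is a tuple $g=(g_0,\dots,g_n)$ of polynomials of degree at most $k$ such that
$$\sum_{i=0}^n\|f^{(i)}-g_i\|_2^2\le\eta^2.$$
A *lookup* takes a pair $(i,S)$ and returns $\hat g_i(S)$.

> $\mathrm{Evaluate}(g,t,x)$
>
> **Input:** Lookup access to a sketch $g$ of degree $k$, a depth $t$, and a point $x$.
>
> **Output:** A prediction for $f(x)$.
>
> 1. Let $\pi$ be the empty restriction.
> 2. Repeat $\min\{t,n\}$ times:
>    - For each $i\in[n]\setminus\mathrm{dom}(\pi)$, compute $\mathbb E[(g_i)_\pi]$ by (1), summing over $|S|\le k$.
>    - Choose the $i$ with the largest value, breaking ties by index. Extend $\pi$ by fixing variable $i$ to $x_i$.
> 3. Compute $\mathbb E[(g_0)_\pi]$ by (1). Return 1 if it is at least $\frac12$, and 0 otherwise.

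*Figure 1: Following one path of the greedy tree, with influences computed from a sketch.*

**Lemma 9** (Evaluation lemma). *Let $f$ have a decision tree of size at most $M$, where $M\ge2$, and let $\varepsilon\in(0,\frac12]$. Let $g$ be a $(k,\eta)$-sketch of $f$ with $\eta\le\varepsilon/(4\log M)$, and set*
$$t=\left\lceil2\log M\cdot\log(2M/\varepsilon)\cdot\ln\frac{\log M}{\varepsilon}\right\rceil.$$
*The function $h(x)=\mathrm{Evaluate}(g,t,x)$ has the following properties.*

1. *Few lookups: computing $h(x)$ takes at most $(n+1)(t+1)^{k+1}$ lookups.*
2. *Small error: $\Pr[h(\boldsymbol x)\ne f(\boldsymbol x)]\le\varepsilon$.*

*Proof of the first guarantee.* The procedure evaluates at most $tn+1$ sums. Each ranges over the subsets of size at most $k$ of a set of size at most $t$, and there are at most $(t+1)^k$ such subsets. $\blacksquare$

For the second guarantee, let $\boldsymbol\pi_j$ be the restriction after $j$ rounds on the random input $\boldsymbol x$. Define
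$$\mathrm{err}(\pi)=\max_{0\le i\le n}\Big|\mathbb E\big[(f^{(i)}-g_i)_\pi\big]\Big|.$$

**Claim 10** (Accuracy at every depth). *For every $j$, we have $\mathbb E[\mathrm{err}(\boldsymbol\pi_j)]\le\eta$.*

*Proof.* The sketch is fixed, and the next variable depends only on the values already read. The first $j$ rounds therefore form a decision tree, and conditioned on $\boldsymbol\pi_j$, the point $\boldsymbol x$ is uniform on the corresponding subcube. Applying Jensen's inequality in the first and last steps,
$$\big(\mathbb E[\mathrm{err}(\boldsymbol\pi_j)]\big)^2\le\mathbb E\big[\mathrm{err}(\boldsymbol\pi_j)^2\big]\le\sum_{i=0}^n\mathbb E\Big[\mathbb E\big[f^{(i)}-g_i\,\big|\,\boldsymbol\pi_j\big]^2\Big]\le\sum_{i=0}^n\|f^{(i)}-g_i\|_2^2.$$
The right side is at most $\eta^2$. $\blacksquare$

*Proof of the second guarantee of Lemma 9.* Let
$$I_j=\mathbb E[\mathrm{Inf}(f_{\boldsymbol\pi_j})],\qquad\beta_j=\mathbb E[\mathrm{bias}(f_{\boldsymbol\pi_j})],\qquad r=\min\{t,n\}.$$
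Bias is a concave function of the mean, so $\beta_j$ is nonincreasing in $j$. Every restriction of $f$ has a tree of size at most $M$, so Fact 6 applies to all of them.

We first show that $\beta_r\le\varepsilon/2$. If $r=n$, then $\beta_r=0$. Otherwise $r=t$, and we suppose for contradiction that $\beta_t>\varepsilon/2$. Then $\beta_j>\varepsilon/2$ for all $j\le t$.

Fixing a variable at random removes its own influence and preserves every other influence in expectation. Thus $I_j-I_{j+1}$ is the expected influence of the variable chosen at $\boldsymbol\pi_j$. By (2), this influence is within $2\,\mathrm{err}(\boldsymbol\pi_j)$ of the largest one. Fact 6(2) and Claim 10 give, for $j<t$,
$$I_j-I_{j+1}\ge\frac{2\beta_j}{\log M}-2\eta\ge\frac{\beta_j}{\log M}.\tag{4}$$
The function $\beta\mapsto\beta\log(M/\beta)$ is concave, so Fact 6(4) gives
$$I_j\le2\beta_j\log(M/\beta_j)\le2\beta_j\log(2M/\varepsilon).\tag{5}$$
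Combining (4) and (5),
$$I_{j+1}\le\left(1-\frac1{2\log M\cdot\log(2M/\varepsilon)}\right)I_j.$$
Since $I_0\le\log M$, the choice of $t$ ensures that $I_t\le\varepsilon$. Fact 6(3) then gives $\beta_t\le I_t/2\le\varepsilon/2$, a contradiction.

It remains to account for the labels. Suppose that Step 3 assigns the less likely value of $f_\pi$ to a leaf $\pi$. Then $\frac12$ lies between $\mathbb E[f_\pi]$ and $\mathbb E[(g_0)_\pi]$, so $|\mathbb E[f_\pi]-\frac12|\le\mathrm{err}(\pi)$. The error within this leaf is
$$\mathrm{bias}(f_\pi)+2\left|\mathbb E[f_\pi]-\tfrac12\right|\le\mathrm{bias}(f_\pi)+2\,\mathrm{err}(\pi).$$
At every other leaf the error is $\mathrm{bias}(f_\pi)$. Averaging over the leaves and using Claim 10,
$$\Pr[h(\boldsymbol x)\ne f(\boldsymbol x)]\le\beta_r+2\eta\le\varepsilon.\qquad\blacksquare$$

### 4.1 Obtaining a sketch from examples

**Lemma 11.** *Let $k,L\ge1$ and $\eta,\delta\in(0,1)$, and suppose that*
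$$\sum_{i=0}^n\sum_{|S|>k}\widehat{f^{(i)}}(S)^2\le\frac{\eta^2}2\qquad\text{and}\qquad\sum_{i=0}^n\sum_{|S|\le k}\big|\widehat{f^{(i)}}(S)\big|\le L.\tag{6}$$
*Suppose also that $f$ is monotone or that 1-local queries are available. Then a sample of*
$$m=O\!\left(\frac{L^2}{\eta^4}\big(k\log(n+1)+\log(1/\delta)\big)\right)$$
*examples defines a tuple $g$ that is a $(k,\eta)$-sketch of $f$ with probability at least $1-\delta$. Each lookup is a deterministic $\mathrm{poly}(m,n)$-time computation on the stored data.*

*Proof.* For each $i$ and each $|S|\le k$, we have an unbiased estimator of $\widehat{f^{(i)}}(S)$ with values in $[-2,2]$:

- For $i=0$, use $f(\boldsymbol x)\chi_S(\boldsymbol x)$.
- For $i\ge1$ with 1-local queries, use $f^{(i)}(\boldsymbol x)\chi_S(\boldsymbol x)$. We query and store the labels of all neighbors of each example.
- For $i\ge1$ and monotone $f$, use $2f(\boldsymbol x)\chi_{S\cup\{i\}}(\boldsymbol x)$ if $i\notin S$, and $0$ otherwise. This is unbiased by (3).

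Let $a_{i,S}$ be the average of the estimator over the sample, and let $\theta=\eta^2/(6L)$. There are at most $(n+1)^{k+1}$ pairs $(i,S)$. By Hoeffding's inequality and a union bound, with probability at least $1-\delta$,
$$\big|a_{i,S}-\widehat{f^{(i)}}(S)\big|\le\theta\quad\text{for all } i \text{ and all } |S|\le k.\tag{7}$$

Set $\hat g_i(S)=a_{i,S}$ if $|S|\le k$ and $|a_{i,S}|>2\theta$, and set $\hat g_i(S)=0$ otherwise. A coefficient is computed only when it is looked up.

Assume (7), fix a pair with $|S|\le k$, and write $c=\widehat{f^{(i)}}(S)$. If the estimate is kept, then $|c|>\theta$, and the squared error is at most $\theta^2\le\theta|c|$. If it is discarded, then $|c|\le3\theta$, and the squared error is $c^2\le3\theta|c|$. Parseval's identity and (6) now give
$$\sum_{i=0}^n\|f^{(i)}-g_i\|_2^2\le3\theta L+\frac{\eta^2}2=\eta^2.\qquad\blacksquare$$

## 5 Learning decision trees

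We prove Theorems 1 and 2 together, since they differ only in the estimator used in Lemma 11. The algorithm has three steps:

1. Draw a sample that defines a sketch $g$.
2. Run the algorithm of Fact 7 on $h=\mathrm{Evaluate}(g,t,\cdot)$.
3. Estimate the coefficients of $f$ on the resulting list.

The next claim shows that the large coefficients of $h$ suffice to describe $f$.

**Claim 12.** *Suppose that $\sum_S|\hat f(S)|\le s$ and $\|f-h\|_2^2\le\varepsilon_0$. If $\mathcal L$ contains every $S$ with $|\hat h(S)|\ge\tau$, then*
$$\sum_{S\notin\mathcal L}\hat f(S)^2\le2\tau s+\varepsilon_0.$$

*Proof.* Call the left side $W$. By the Cauchy–Schwarz inequality,
$$W=\sum_{S\notin\mathcal L}\hat f(S)\hat h(S)+\sum_{S\notin\mathcal L}\hat f(S)\big(\hat f(S)-\hat h(S)\big)\le\tau s+\sqrt{W\varepsilon_0}\le\tau s+\frac{W+\varepsilon_0}2.$$
Rearranging gives the claim. $\blacksquare$

*Proof of Theorems 1 and 2.* Set
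$$\varepsilon_0=\frac\varepsilon{16},\qquad\eta=\frac{\varepsilon_0}{4\log s},\qquad k=\left\lceil\log\frac{2s^3}{\eta^2}\right\rceil,\qquad L=s^3,\qquad\tau=\frac\varepsilon{32s}.$$
We allow each of the three steps a failure probability of $1/300$.

**Correctness.** A size-$s$ tree involves at most $s-1$ variables, so at most $s$ of the functions $f^{(0)},\dots,f^{(n)}$ are nonzero. Each has a decision tree of size at most $s^2$: to compute $f^{(i)}(x)$ for $i\ge1$, run the tree for $f$ on $x$ and then on $x^{\oplus i}$. By Fact 6(1), the two sums in (6) are at most $s^32^{-k}\le\eta^2/2$ and $s^3=L$, respectively.

Lemma 11 therefore supplies a $(k,\eta)$-sketch. By Lemma 9 with $M=s$ and error $\varepsilon_0$, the function $h$ satisfies
$$\|f-h\|_2^2=\Pr[f(\boldsymbol x)\ne h(\boldsymbol x)]\le\varepsilon_0.$$

Once the sample is drawn, $h$ is a fixed function that we can evaluate anywhere with no further access to $f$. We apply Fact 7 to $h$ with threshold $\tau$ and obtain a list $\mathcal L$ of $O(s^2/\varepsilon^2)$ sets. By Claim 12,
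$$\sum_{S\notin\mathcal L}\hat f(S)^2\le\varepsilon/8.$$

Using $\mathrm{poly}(s/\varepsilon)$ fresh examples, we compute estimates $c_S$ with $\sum_{S\in\mathcal L}(c_S-\hat f(S))^2\le\varepsilon/8$. The polynomial $p=\sum_{S\in\mathcal L}c_S\chi_S$ then satisfies $\|f-p\|_2^2\le\varepsilon/4$. We output $\mathbb 1[p\ge\frac12]$. Wherever this hypothesis is wrong we have $|f-p|\ge\frac12$, so its error is at most $4\|f-p\|_2^2\le\varepsilon$.

**Efficiency.** We have $k=O(\log(s/\varepsilon))$ and $t=O(\log^3(s/\varepsilon))$. Lemma 11 uses $\mathrm{poly}(s/\varepsilon)\cdot\log n$ examples, and each lookup takes time $\mathrm{poly}(n,s/\varepsilon)$. Fact 7 makes $\mathrm{poly}(n,s/\varepsilon)$ evaluations of $h$. By the first guarantee of Lemma 9, the total time is
$$\mathrm{poly}(n,s/\varepsilon)\cdot(t+1)^{k+1}=\mathrm{poly}(n)\cdot(s/\varepsilon)^{O(\log\log(s/\varepsilon))}.\qquad\blacksquare$$

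## 6 Learning beyond small decision trees

In Lemma 9, the tree size $M$ affects the number of lookups only through the base $t+1$, which is polylogarithmic in $M/\varepsilon$. The exponent is set by the degree of the sketch. We can therefore afford targets with much larger trees, provided that they have low-degree approximations.

### 6.1 Exactly learning functions of low degree

**Fact 13.** *Let $f:\{\pm1\}^n\to\{0,1\}$ have degree at most $d$. Then all of its Fourier coefficients are integer multiples of $2^{-d}$, and it has a decision tree of depth at most $2d^3$.*

The first statement holds because $f$ has integer coefficients as a polynomial in the variables $(1+x_i)/2$. The second is due to Midrijānis [Mid04].

*Proof of Theorem 3.* For $i\ge1$, the function $f^{(i)}(x)=(f(x)-f(x^{\oplus i}))^2$ is Boolean and has degree at most $2d$. The coefficients of $f^{(0)},\dots,f^{(n)}$ are thus all multiples of $2^{-2d}$.

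Use the estimators of Lemma 11 with $k=2d$. A sample of $2^{O(d)}\log n$ examples ensures (7) with $\theta=2^{-2d-2}$, except with probability $1/200$. Rounding each estimate to the nearest multiple of $2^{-2d}$ then recovers the coefficient exactly. This gives lookup access to a $(2d,0)$-sketch.

Apply Lemma 9 with $M=2^{2d^3}$ and $\varepsilon=2^{-d-2}$, so that $t=O(d^7)$. The resulting function $h$ can be evaluated in time $\mathrm{poly}(n)\cdot d^{O(d)}$. For every $S$,
$$|\hat f(S)-\hat h(S)|\le\Pr[f(\boldsymbol x)\ne h(\boldsymbol x)]\le2^{-d-2}.$$
If $\hat f(S)\ne0$, then $|\hat f(S)|\ge2^{-d}$, and hence $|\hat h(S)|\ge2^{-d-1}$. Fact 7, with $\tau=2^{-d-1}$ and $\delta=1/200$, lists all such sets using $\mathrm{poly}(n,2^d)$ evaluations of $h$. Looking up $\hat g_0(S)=\hat f(S)$ for each listed set gives the complete Fourier expansion of $f$. $\blacksquare$

### 6.2 Monotone functions with a small DNF and a small CNF

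We may assume that $n,s\ge4$ and $\varepsilon\le\frac12$. We use two known results.

**Fact 14** ([EH89]). *A function with an $s$-term DNF and an $s$-clause CNF has a decision tree of size $2^{O(\log^2s\cdot\log n)}$.*

**Fact 15** ([Tal17], building on [Man95]). *There is a constant $C\ge1$ such that, for every $s$-term DNF $f$ and every $j\ge0$,*
$$\sum_{|S|\ge j}\hat f(S)^2\le C\cdot2^{-j/(C\log s)}\qquad\text{and}\qquad\sum_{|S|=j}|\hat f(S)|\le(C\log s)^{j+1}.$$

*Proof of Theorem 4.* Let $M$ be the size bound of Fact 14, so that $\log M=O(\lambda^3)$. Set $\eta=\varepsilon/(4\log M)$ and $a=C\log s$.

By (3) and Fact 15,
$$\sum_{i=0}^n\sum_{|S|>k}\widehat{f^{(i)}}(S)^2\le5\sum_{|U|>k}|U|\,\hat f(U)^2\le5C\sum_{j>k}j\,2^{-j/a}=O\big(a(k+a)2^{-k/a}\big).$$
This is at most $\eta^2/2$ for some $k=O(a\log(a/\eta))=O(\log s\cdot\log(\lambda/\varepsilon))$. For this $k$, the same two results give
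$$\sum_{i=0}^n\sum_{|S|\le k}\big|\widehat{f^{(i)}}(S)\big|\le(2k+3)\sum_{|U|\le k+1}|\hat f(U)|\le(\log s)^{O(k)}.$$
Thus (6) holds with $L=(\log s)^{O(k)}$, and Lemma 11 supplies a $(k,\eta)$-sketch.

We output the stored sample together with the procedure $\mathrm{Evaluate}(g,t,\cdot)$, where $t=\lambda^{O(1)}$ is the depth from Lemma 9. By that lemma, the hypothesis has error at most $\varepsilon$. Drawing the sample and evaluating the hypothesis each take time
$$\mathrm{poly}(n,L/\eta)\cdot(t+1)^{k+1}=\mathrm{poly}(n)\cdot\lambda^{O(\log s\,\cdot\,\log(\lambda/\varepsilon))}.\qquad\blacksquare$$

## 7 Conclusion

A polynomial-size sample is enough to follow the greedy tree of a monotone decision tree to polylogarithmic depth. This reduces the time for learning such trees to inverse-polynomial error from $n^{O(\log n)}$ to $n^{O(\log\log n)}$.

Whether time $\mathrm{poly}(n,s,1/\varepsilon)$ is possible remains open. Only one step of our algorithm is superpolynomial: the sum in (1), which runs over all small subsets of the variables on a path. In the setting of Theorem 1, only $\mathrm{poly}(s/\varepsilon)$ of its terms are nonzero, because each retained estimate corresponds to a true coefficient of magnitude more than $\theta$. A polynomial-time way to locate those terms would give a fully polynomial algorithm.
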